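\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sd}{\mathbin{\triangle}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\title[Eigenvalue ratios and Bakry-\'Emery curvature]{Eigenvalue ratios, Bakry-\'Emery Ricci curvature and heat content for manifolds and graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
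We show that the eigenvalues of a weighted manifold with non-negative Bakry-\'Emery curvature satisfy $\lambda_k\le C(k/l)^2\lambda_l$ for all $k\ge l\ge1$, with a universal constant $C$. In particular, consecutive eigenvalues are comparable, which answers a question of Funano and Shioya. The proof covers negative curvature bounds and graphs with an ellipticity condition. As an application, we determine the optimal growth of multi-way isoperimetric constants.
\end{abstract}

\maketitle

\section{Introduction}

Lower Ricci curvature bounds strongly restrict the spectrum of the Laplacian. The classical eigenvalue estimates \cite{Cheng,LY} depend on the dimension. Gradient estimates for the heat semigroup in the spirit of Bakry and \'Emery \cite{BE,BGL} do not, and they have led to dimension free relations between spectral gap, isoperimetry and concentration \cite{BL,Ledoux,Milman}. Concerning higher eigenvalues, Funano and Shioya \cite{FS} discovered that $\lambda_k\le C_k\lambda_1$ on closed weighted manifolds of non-negative Bakry-\'Emery curvature, where $C_k$ depends on $k$ only. Funano \cite{F13} showed that $C_k$ grows at most exponentially, and Liu \cite{Liu} obtained the optimal order $k^2$. Discrete counterparts can be found in \cite{KKRT,LP}.

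These results compare $\lambda_k$ with the first eigenvalue. They leave open a question which goes back to Funano and Shioya, see \cite{FS,F13,F16,F24}: is there a universal constant $C$ such that non-negative curvature implies
\begin{equation}\label{e:question}
\lambda_{k+1}\le C\lambda_k,\qquad k\ge1\,?
\end{equation}
In this article, we give a positive answer, and we find the optimal order of all ratios $\lambda_k/\lambda_l$.

We consider weighted manifolds and locally finite graphs $b$ over a discrete measure space $(X,m)$, with eigenvalues $\lambda_0\le\lambda_1\le\ldots$ (see Section~\ref{s:setup} for definitions). For graphs, we use the ellipticity condition of Keller and M\"unch \cite{KM} and the minimal jump rate,
\begin{equation}\tag{EC}
\sup_{x,y\in X}\frac{b(x,y)}{m(x)m(y)}<\infty,
\end{equation}
\[
q:=\inf\Big\{\frac{b(x,y)}{m(x)}\;\Big|\; b(x,y)>0\Big\}.
\]
Every finite graph satisfies (EC) and $q>0$. Every combinatorial graph, i.e., $b\in\{0,1\}$ and $m\equiv1$, satisfies (EC) and $q=1$.

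\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that the following holds for all $K\ge0$ and all integers $k\ge l\ge1$.
\begin{itemize}
\item[(a)] On every weighted manifold satisfying $CD(-K,\infty)$,
\begin{equation}\label{e:main}
\lambda_k\le C\,\frac{k^2}{l^2}\,(\lambda_l+K).
\end{equation}
\item[(b)] On every connected locally finite graph satisfying $\mathrm{(EC)}$, $q>0$ and $CD(-K,\infty)$, the estimate \eqref{e:main} holds whenever its right hand side is at most $q$.
\end{itemize}
\end{theorem}

For $K=0$, part (a) gives \eqref{e:question} and, more strongly, $\lambda_{2k}\le4C\lambda_k$. The exponent $2$ is optimal, and the restriction in (b) cannot be dropped, see Section~\ref{s:examples}. Our proof gives $C=2^{93}$. We have not tried to optimize this value.

We compare the theorem with earlier work. The case $l=1$, $K=0$ of (a) is, up to the constant, Liu's estimate $\lambda_k\le641k^2\lambda_1$, which yields \eqref{e:question} with a constant of order $k^2$. For convex Euclidean domains, Funano \cite{F16,F24} proved estimates for $\lambda_{k+1}/\lambda_k$ that depend on the dimension. To the best of our knowledge, no bound independent of both $k$ and the dimension was known, even for convex domains.

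For finite graphs, Liu and Peyerimhoff \cite{LP} treated the case $l=1$, $K=0$ with a factor depending on the maximal degree. The volume doubling property recently established in \cite{GHH} depends on the degree as well. In contrast, (b) involves no degree bound.

Our method builds on an idea from \cite{KM}. There, gradient estimates are proven under (EC), and they are used in \cite[Theorem~6.1]{KM} to turn a set $E$ into a cut-off function with small gradient by truncating $P_t1_E$. We cut $P_t1_E$ into many thin layers instead of one. If $E$ solves a suitable minimization problem, then half of these layers have comparable measure, and each of them carries a test function. In this way, $j$ almost invariant sets produce $Mj$ test functions at the price of a factor $M^2$ in the energy. The obstacle is that $j$ small eigenvalues do not provide almost invariant sets in general, since the higher order Cheeger inequality \cite{LOT} loses an unavoidable factor $\log j$. We show that this loss only occurs when the number of eigenvalues grows quickly anyway.

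Section~\ref{s:setup} fixes the setting. In Section~\ref{s:heat} we show that the heat content of a set grows at most like the square root of time. This is used in Section~\ref{s:split} to split sets into layers. Section~\ref{s:dichotomy} contains the alternative between fast growth of the spectrum and localization, and Section~\ref{s:proof} combines these tools to prove Theorem~\ref{thm:main}. We then give applications to isoperimetric constants and finite graphs, and we close with examples.

\section{Setup and notation}\label{s:setup}

Throughout, $K\ge0$ and $(X,m)$ is a space of one of the following two types.

A \emph{weighted manifold} is a connected Riemannian manifold $X$, either complete without boundary or compact with convex boundary, with a measure $m=e^{-V}\mathrm{vol}$ for a smooth function $V$. We let $\Gamma(f,g)=\langle\nabla f,\nabla g\rangle$ and $D(Q)=W^{1,2}(X,m)$. The condition $CD(-K,\infty)$ means $\mathrm{Ric}+\mathrm{Hess}\,V\ge-K$. For manifolds, we set $q=\infty$.

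A \emph{graph} consists of a countable set $X$, a function $m:X\to(0,\infty)$ and a symmetric function $b:X\times X\to[0,\infty)$ vanishing on the diagonal. We call $x,y$ neighbors if $b(x,y)>0$. We always assume that the graph is connected, that every vertex has finitely many neighbors, and that (EC) and $0<q<\infty$ hold. Let
\[
\Delta f(x)=\sum_{y\in X}\frac{b(x,y)}{m(x)}(f(y)-f(x)),\qquad
2\Gamma(f,g)=\Delta(fg)-f\Delta g-g\Delta f.
\]
The condition $CD(-K,\infty)$ means $\frac12\Delta\Gamma(f,f)-\Gamma(f,\Delta f)\ge-K\Gamma(f,f)$ for all $f$. The space $D(Q)$ is the closure of the finitely supported functions with respect to the norm $(\|f\|_2^2+\|\Gamma(f,f)\|_1)^{1/2}$.

In both cases, we write $\Gamma(f)=\Gamma(f,f)$ and consider on $D(Q)\subseteq L^2(X,m)$ the Dirichlet form
\[
Q(f,g)=\int_X\Gamma(f,g)\,dm,\qquad Q(f)=Q(f,f).
\]
Let $L\ge0$ be the associated self-adjoint operator, which has Neumann conditions if there is a boundary. With the Rayleigh quotient $R(f)=Q(f)/\|f\|_2^2$, we define
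\[
\lambda_k=\inf_{\substack{W\subseteq D(Q)\\ \dim W=k+1}}\ \sup_{f\in W\setminus\{0\}}R(f),\qquad k\ge0,
\]
where $k<\#X$ for finite graphs. If $L$ has discrete spectrum, these are its eigenvalues with multiplicity. In particular, $0=\lambda_0<\lambda_1$ for compact manifolds and finite graphs.

The semigroup $P_t=e^{-tL}$ has a strictly positive symmetric kernel $p_t$ and satisfies $P_t1\le1$. For $f\in L^2(X,m)$, we have
\begin{equation}\label{e:approx}
\langle f,f-P_tf\rangle=\frac12\iint p_t(x,y)(f(x)-f(y))^2\,dm(x)\,dm(y)+\int(1-P_t1)f^2\,dm.
\end{equation}
Divided by $t$, this quantity increases to $Q(f)$ as $t\searrow0$, and the limit is finite if and only if $f\in D(Q)$. We record two consequences.

First, for $\Phi=(\varphi_1,\ldots,\varphi_n)\in D(Q)^n$, let $Q(\Phi)=\sum_iQ(\varphi_i)$. If $\Theta:\R^n\to\R^{n'}$ is Lipschitz with respect to the Euclidean norms and $\Theta(0)=0$, then $\Theta\circ\Phi\in D(Q)^{n'}$ and
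\begin{equation}\label{e:contraction}
Q(\Theta\circ\Phi)\le\Lip(\Theta)^2\,Q(\Phi).
\end{equation}

Second, we call functions $\psi_i\in D(Q)$ \emph{disjoint} if they are non-negative and non-zero and the sets $\{\psi_i>0\}$ are pairwise disjoint. Relations between sets are understood up to null sets. For fixed $x,y$, at most two of the differences $\psi_i(x)-\psi_i(y)$ are non-zero, so $Q(\sum_ia_i\psi_i)\le2\sum_ia_i^2Q(\psi_i)$ for $a_i\in\R$. Hence,
\begin{equation}\label{e:disjoint}
\lambda_k\le2\max_{0\le i\le k}R(\psi_i)\qquad\text{for disjoint }\psi_0,\ldots,\psi_k.
\end{equation}

From now on, we assume $CD(-K,\infty)$. It implies
\[
\frac{1-e^{-2Kt}}{K}\,\Gamma(P_tf)\le P_tf^2-(P_tf)^2,\qquad t>0,
\]
for bounded non-negative $f\in L^2(X,m)$, where the prefactor is $2t$ if $K=0$. For manifolds, see \cite[Section~4.7]{BGL} and, in the presence of a boundary, \cite[Chapter~3]{Wang}. For graphs and finitely supported $f\ge0$, this is \cite[Theorem~1.1~(v)]{KM} with $n=\infty$, and it extends by monotone convergence and local finiteness. If $0\le f\le1$, the right hand side is at most $P_tf-(P_tf)^2\le1/4$. If $2Kt\le1$, the prefactor is at least $t$. Thus, for every set $E$ of finite measure,
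\begin{equation}\label{e:gradient}
\Gamma(P_t1_E)\le\frac1{4t},\qquad t>0,\ 2Kt\le1.
\end{equation}

\section{The heat content}\label{s:heat}

For a set $E$ of finite measure and $t>0$, the heat that has left $E$ at time $t$ is
\[
H_t(E):=\langle1_E,1_E-P_t1_E\rangle.
\]
We refer to it as the \emph{heat content} and use it as a perimeter at the length scale $\sqrt t$. Since $0\le P_t1_E\le1$ and $\int P_t1_E\,dm\le m(E)$, we have
\begin{equation}\label{e:L1}
\|1_E-P_t1_E\|_1\le2H_t(E).
\end{equation}
The semigroup property alone allows $H_t(E)$ to grow linearly in $t$. The curvature bound improves this.

\begin{proposition}[Square root growth]\label{p:growth}
Let $0<s\le t$ with $2Kt\le1$ and $qs\ge32$. Then, for all sets $E$ of finite measure,
\[
H_t(E)\le20\sqrt{t/s}\;H_s(E).
\]
\end{proposition}

We need two lemmas. The first one is the cut-off construction of \cite{KM}, supplemented by information on the support of the gradient.

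\begin{lemma}[Cut-off functions]\label{l:cutoff}
Let $m(E)<\infty$, let $t>0$ with $2Kt\le1$, and let $u=P_t1_E$. Let $I$ be a compact interval, and let $\chi:\R\to\R$ be Lipschitz, with $\chi(0)=0$, and constant on each component of $\R\setminus I$. Then, $\chi\circ u\in D(Q)$ and
\[
\Gamma(\chi\circ u)^{1/2}\le\frac{\Lip(\chi)}{2\sqrt t}\,1_{\{\dist(u,I)\le(2qt)^{-1/2}\}}.
\]
\end{lemma}

\begin{proof}
We have $\chi\circ u\in D(Q)$ by \eqref{e:contraction}, and $\Gamma(\chi\circ u)\le\Lip(\chi)^2/(4t)$ by \eqref{e:gradient}. On a manifold, $\nabla(\chi\circ u)$ vanishes on $\{u\notin I\}$. On a graph, neighbors $x,y$ satisfy
\[
\frac q2(u(y)-u(x))^2\le\Gamma(u)(x)\le\frac1{4t}.
\]
So, if $\dist(u(x),I)>(2qt)^{-1/2}$, the values of $u$ at $x$ and at all its neighbors lie in one component of $\R\setminus I$. In this case, $\Gamma(\chi\circ u)(x)=0$.
\end{proof}

The second lemma is the argument from Ledoux's proof of Buser's inequality \cite{Ledoux}.

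\begin{lemma}\label{l:ledoux}
Let $m(E)<\infty$, $g\in D(Q)$ and $t>0$ with $2Kt\le1$. Then,
\[
H_t(E)\le\|1_E-g\|_1+\sqrt t\,\|\Gamma(g)^{1/2}\|_1.
\]
\end{lemma}

\begin{proof}
We write $H_t(E)=\langle1_E-P_t1_E,1_E-g\rangle+\langle1_E-P_t1_E,g\rangle$. The first term is at most $\|1_E-g\|_1$ since $|1_E-P_t1_E|\le1$. By the Cauchy-Schwarz inequality for $\Gamma$ and \eqref{e:gradient}, the second term satisfies
\[
\langle1_E-P_t1_E,g\rangle=\int_0^tQ(P_r1_E,g)\,dr\le\|\Gamma(g)^{1/2}\|_1\int_0^t\frac{dr}{2\sqrt r}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:growth}]
Let $u=P_s1_E$ and $g=\chi\circ u$, where $\chi$ is $0$ on $(-\infty,3/8]$, is $1$ on $[5/8,\infty)$ and is affine in between. Then, $|1_E-g|\le2|1_E-u|$, so $\|1_E-g\|_1\le4H_s(E)$ by \eqref{e:L1}. Since $(2qs)^{-1/2}\le1/8$, Lemma~\ref{l:cutoff} and \eqref{e:L1} give
\[
\|\Gamma(g)^{1/2}\|_1\le\frac2{\sqrt s}\,m(\{1/4\le u\le3/4\})\le\frac8{\sqrt s}\|1_E-u\|_1\le\frac{16}{\sqrt s}H_s(E).
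\]
By Lemma~\ref{l:ledoux}, we conclude $H_t(E)\le(4+16\sqrt{t/s})H_s(E)$.
\end{proof}

\section{Splitting sets into layers}\label{s:split}

The next proposition produces $M$ test functions from each member of a family of almost invariant sets.

\begin{proposition}[Splitting]\label{p:split}
Let $M\in\N$ and $s>0$ with $2KM^2s\le1$ and $qs\ge2^{12}$. Let $j\ge2$, and let $S_1,\ldots,S_j$ be pairwise disjoint sets of finite measure with
\[
H_s(S_i)<\frac{m(S_i)}{640M},\qquad i=1,\ldots,j.
\]
Then, there are $Mj$ disjoint functions with Rayleigh quotient at most $2^{23}/s$.
\end{proposition}

The sets $S_i$ may be irregular, so we first replace them by almost minimizers of the heat content. The functional below is a non-local variant of the one studied in \cite{CE}. Its two penalties are chosen to be different in order to keep the sets disjoint.

\begin{lemma}[Regularization]\label{l:regular}
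Let $s,\beta>0$ and $j\ge2$. Let $S_1,\ldots,S_j$ be pairwise disjoint sets of finite measure with $H_s(S_i)<\beta m(S_i)$. Then, there are pairwise disjoint sets $E_1,\ldots,E_j$ of finite measure such that, for all $i$ and all sets $A$ of finite measure,
\[
0<H_s(E_i)\le H_s(A)+2\beta\,m(E_i\sd A).
\]
\end{lemma}

\begin{proof}
For sets $A,B$ of finite measure, expanding the quadratic form gives
\begin{align}
H_s(A)+H_s(B)-H_s(A\cup B)-H_s(A\cap B)&=2\langle1_{A\setminus B},P_s1_{B\setminus A}\rangle\ge0,\label{e:sub}\\
H_s(A)+H_s(B)-H_s(A\setminus B)-H_s(B\setminus A)&=2\langle1_{A\cap B},1_{A\cup B}-P_s1_{A\cup B}\rangle\ge0.\label{e:posi}
\end{align}
On sets of finite measure, consider
\[
F_i(A)=H_s(A)+\beta\,m(S_i\setminus A)+2\beta\,m(A\setminus S_i).
\]

We first show that $F_i$ has a minimizer. Let $G=F_i-\inf F_i\ge0$. By \eqref{e:sub},
\[
G(A\cup B)\le G(A\cup B)+G(A\cap B)\le G(A)+G(B).
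\]
Choose $A_n$ with $G(A_n)\le2^{-n}$. Then, $G(A_n\cup\ldots\cup A_{n'})\le2^{1-n}$ for all $n'\ge n$. The last term of $F_i$ shows that the measures of these unions are bounded, so $U_n=\bigcup_{n'\ge n}A_{n'}$ has finite measure. Since $F_i$ is continuous with respect to the distance $m(A\sd B)$, we get $G(U_n)\le2^{1-n}$, and $E_i=\bigcap_nU_n$ is a minimizer. The inequality $F_i(E_i)\le F_i(A)$ gives the asserted upper bound on $H_s(E_i)$.

Next, let $i\ne i'$. We replace $E_i$ by $E_i\setminus E_{i'}$ and $E_{i'}$ by $E_{i'}\setminus E_i$. A point of $E_i\cap E_{i'}$ lies in at most one of $S_i,S_{i'}$. So, it contributes at least $2\beta$ to the penalties before the replacement and at most $\beta$ afterwards. Together with \eqref{e:posi}, this gives
\[
F_i(E_i\setminus E_{i'})+F_{i'}(E_{i'}\setminus E_i)\le F_i(E_i)+F_{i'}(E_{i'})-\beta\,m(E_i\cap E_{i'}).
\]
Minimality forces $m(E_i\cap E_{i'})=0$.

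Finally, $F_i(S_i)=H_s(S_i)<\beta m(S_i)=F_i(\emptyset)$, so all $E_i$ have positive measure. For $i'\neq i$, we have $1-P_s1_{E_i}\ge P_s1_{E_{i'}}>0$. Integrating over $E_i$ yields $H_s(E_i)>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:split}]
Let $E_1,\ldots,E_j$ be the sets given by Lemma~\ref{l:regular} for $\beta=1/(640M)$, and let $t=M^2s$. Since $\sum_iP_t1_{E_i}\le1$, the sets $\{P_t1_{E_i}>1/2\}$ are pairwise disjoint. Hence, it suffices to find, for a fixed $E=E_i$ and $u=P_t1_E$, a family of $M$ disjoint functions which vanish outside of $\{u>1/2\}$ and have Rayleigh quotient at most $2^{23}/s$.

Let $\gamma=H_s(E)>0$. By \eqref{e:L1} and Proposition~\ref{p:growth},
\begin{equation}\label{e:close}
\|1_E-u\|_1\le2H_t(E)\le40M\gamma.
\end{equation}
Let $w=1/(64M)$ and note that $(2qt)^{-1/2}<w$. For $a=1,\ldots,2M$, we define the levels $\theta_a=\frac12+4(2a-1)w$ and the layers
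\[
Z_a=\{|u-\theta_a|\le2w\}\quad\subseteq\quad Y_a=\{|u-\theta_a|<4w\}.
\]

We bound the layers from above. The sets $Y_a$ are pairwise disjoint and contained in $\{1/2<u<3/4\}$, where $|1_E-u|\ge1/4$. By \eqref{e:close}, we get $\sum_am(Y_a)\le160M\gamma$. So, at least $M$ of the $2M$ indices $a$ satisfy
\begin{equation}\label{e:upper}
m(Y_a)\le160\gamma.
\end{equation}

We bound the layers from below. Let $A=\{u>\theta_a\}$. On $E\sd A$, we have $|1_E-u|\ge1/4$, so $m(E\sd A)\le160M\gamma$. By Lemma~\ref{l:regular},
\[
H_s(A)\ge\gamma-2\beta\cdot160M\gamma=\gamma/2.
\]
On the other hand, let $g=\chi\circ u$, where $\chi$ is $0$ below $\theta_a-w$, is $1$ above $\theta_a+w$ and is affine in between. Then, $|1_A-g|\le1_{Z_a}$, and Lemma~\ref{l:cutoff} gives
\[
\Gamma(g)^{1/2}\le\frac1{4w\sqrt t}\,1_{Z_a}=\frac{16}{\sqrt s}\,1_{Z_a}.
\]
Thus, $H_s(A)\le17m(Z_a)$ by Lemma~\ref{l:ledoux}, and we infer
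\begin{equation}\label{e:lower}
m(Z_a)\ge\gamma/34,\qquad a=1,\ldots,2M.
\end{equation}

Now, let $\psi_a=\chi_a\circ u$, where $\chi_a$ is $1$ on $[\theta_a-2w,\theta_a+2w]$, vanishes outside of $(\theta_a-3w,\theta_a+3w)$ and is affine on the two remaining intervals. Then, $1_{Z_a}\le\psi_a\le1_{Y_a}$, so these functions are disjoint and vanish outside of $\{u>1/2\}$. By Lemma~\ref{l:cutoff},
\[
\Gamma(\psi_a)\le\frac1{4w^2t}\,1_{Y_a}=\frac{2^{10}}s\,1_{Y_a}.
\]
For the indices satisfying \eqref{e:upper}, we conclude with \eqref{e:lower} that
\[
R(\psi_a)\le\frac{2^{10}}s\cdot\frac{m(Y_a)}{m(Z_a)}\le\frac{2^{10}\cdot160\cdot34}s\le\frac{2^{23}}s.\qedhere
\]
\end{proof}

\section{Growth or localization}\label{s:dichotomy}

This section does not use the curvature bound. We show that a space of functions with small energy can either be enlarged considerably or be localized without a logarithmic loss.

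\begin{proposition}[Dichotomy]\label{p:dichotomy}
Let $\lambda>0$, and let $W\subseteq D(Q)$ be a subspace of finite dimension $n\ge2$ with $R\le\lambda$ on $W\setminus\{0\}$. Then, at least one of the following statements holds.
\begin{itemize}
\item[(i)] There is a subspace $W'\subseteq D(Q)$ of dimension $32n$ with $R\le32^2\lambda$ on $W'\setminus\{0\}$.
\item[(ii)] There are at least $\max\{2,2^{-10}n\}$ disjoint functions with Rayleigh quotient at most $2^{25}\lambda$.
\end{itemize}
\end{proposition}

We use the radially projected spectral embedding and its isotropy, as introduced by Lee, Oveis Gharan and Trevisan \cite{LOT}. Let $\varphi_1,\ldots,\varphi_n$ be an orthonormal basis of $W$ and $\Phi=(\varphi_1,\ldots,\varphi_n)$, so $Q(\Phi)\le\lambda n$. Let $\nu$ be the image of the measure $|\Phi|^2m$ under the map $\Phi/|\Phi|$ to the unit sphere $\mathbb S\subseteq\R^n$. Then,
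\begin{equation}\label{e:isotropy}
\nu(\mathbb S)=n,\qquad\int_{\mathbb S}\langle\xi,\zeta\rangle^2\,d\nu(\zeta)=1,\qquad\xi\in\mathbb S.
\end{equation}
For $N=2^9$, we measure the mass of $\nu$ near $\pm\xi$ by
\[
\rho(\xi)=\int_{\mathbb S}\langle\xi,\zeta\rangle^{2N}\,d\nu(\zeta)\in[0,1].
\]
If $\rho$ is small on average, then a tensor power of the embedding spans many new directions.

\begin{lemma}\label{l:tensor}
If $\int\rho\,d\nu\le2^{-7}n$, then statement \textup{(i)} holds.
\end{lemma}

\begin{proof}
Define $\Theta:\R^n\to(\R^n)^{\otimes N}$ by $\Theta(0)=0$ and $\Theta(z)=|z|\,(z/|z|)^{\otimes N}$. If $c$ is the cosine of the angle between $z$ and $z'$, then $1-c^N\le N(1-c)$ gives
\[
|\Theta(z)-\Theta(z')|^2=(|z|-|z'|)^2+2|z||z'|(1-c^N)\le N|z-z'|^2.
\]
So, by \eqref{e:contraction}, the components $\Psi_\alpha$ of $\Psi=\Theta\circ\Phi$ satisfy
\[
\sum_\alpha\|\Psi_\alpha\|_2^2=n,\qquad\sum_\alpha Q(\Psi_\alpha)\le N\lambda n.
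\]
Let $\Pi$ be the spectral projection of $L$ for the interval $[0,2N\lambda]$, where $2N=32^2$. The spectral theorem gives $\sum_\alpha\|\Psi_\alpha-\Pi\Psi_\alpha\|_2^2\le n/2$. The finite rank operator $T=\sum_\alpha\langle\,\cdot\,,\Psi_\alpha\rangle\Psi_\alpha$ has the kernel $\langle\Psi(x),\Psi(y)\rangle$, so its Hilbert-Schmidt norm satisfies $\|T\|_{\mathrm{HS}}^2=\int\rho\,d\nu\le2^{-7}n$. If $\Pi$ has finite rank, then
\[
\frac n2\le\sum_\alpha\|\Pi\Psi_\alpha\|_2^2=\operatorname{tr}(\Pi T)\le(\operatorname{rank}\Pi)^{1/2}\,(2^{-7}n)^{1/2}.
\]
In any case, $\operatorname{rank}\Pi\ge32n$, and we choose $W'$ in the range of $\Pi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:dichotomy}]
The continuous function $f\mapsto\|f_+\|_2-\|f_-\|_2$ is odd, so it has a zero $f$ on the connected unit sphere of $W$. Then, $f_+$ and $f_-$ are disjoint and $R(f_\pm)\le2\lambda$ by \eqref{e:contraction}. This proves (ii) if $n\le2^{11}$. So, let $n>2^{11}$. By Lemma~\ref{l:tensor}, we may also assume $\int\rho\,d\nu>2^{-7}n$. As $\rho\le1$ and $\nu(\mathbb S)=n$, the set $G=\{\rho\ge2^{-8}\}$ satisfies
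\[
\nu(G)\ge2^{-8}n.
\]

The function $\sigma(\xi,\zeta)=(1-\langle\xi,\zeta\rangle^2)^{1/2}=2^{-1/2}|\xi\otimes\xi-\zeta\otimes\zeta|$ is a pseudo-metric on $\mathbb S$. Denote its closed balls by $B(\xi,r)$. By \eqref{e:isotropy}, we have for all $\xi\in\mathbb S$
\[
\nu(B(\xi,2/3))\le9/5\le2,\qquad\rho(\xi)\le\nu(B(\xi,1/6))+(35/36)^{N-1}.
\]
Since $(35/36)^{511}\le e^{-511/36}\le2^{-9}$, it follows that $\nu(B(\xi,1/6))\ge2^{-9}$ for $\xi\in G$.

Choose a maximal family $\xi_1,\ldots,\xi_J\in G$ with mutual distances at least $2/3$. It is finite by compactness. The balls $B(\xi_i,2/3)$ cover $G$, so $J\ge2^{-9}n$. On $\R^n$, define
\[
\Theta_i(z)=\Big(\frac{|z|}3-|z-\langle z,\xi_i\rangle\xi_i|\Big)_+ .
\]
For $z\ne0$, this equals $|z|\,(\frac13-\sigma(z/|z|,\xi_i))_+$. Each $\Theta_i$ is $\frac43$-Lipschitz, and the open sets $\{\Theta_i>0\}$ are pairwise disjoint. A segment joining two of these sets contains a point where all $\Theta_i$ vanish. Therefore, the map $(\Theta_1,\ldots,\Theta_J)$ is $\frac43$-Lipschitz as well. For $\psi_i=\Theta_i\circ\Phi$, we obtain
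\[
\sum_{i=1}^JQ(\psi_i)\le\frac{16}9\lambda n,\qquad\|\psi_i\|_2^2\ge\frac1{36}\,\nu(B(\xi_i,1/6))\ge\frac{2^{-9}}{36}.
\]
In particular, the $\psi_i$ are disjoint. At least $J/2\ge2^{-10}n$ of them satisfy $Q(\psi_i)\le\frac{32}9\lambda n/J\le\frac{32}9\cdot2^9\lambda$, and hence $R(\psi_i)\le2^{25}\lambda$. This is (ii).
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

It remains to pass from the functions in Proposition~\ref{p:dichotomy} to the sets in Proposition~\ref{p:split}. This is done by the standard Cheeger argument for the operator $P_s$.

\begin{lemma}\label{l:cheeger}
Let $0\le\psi\in D(Q)$ be non-zero with $R(\psi)\le\lambda$, and let $s>0$ with $s\lambda\le1/4$. Then, there is a set $S\subseteq\{\psi>0\}$ with $0<m(S)<\infty$ and $H_s(S)\le2\sqrt{s\lambda}\,m(S)$.
\end{lemma}

\begin{proof}
Let $\|\psi\|_2=1$ and $S_a=\{\psi^2>a\}$, so $\int_0^\infty m(S_a)\,da=1$. We have $\langle\psi,\psi-P_s\psi\rangle\le s\lambda$. For $v,v'\ge0$, we have $\min\{v,v'\}^2\ge vv'-\sqrt{vv'}\,|v-v'|$. Using this, the Cauchy-Schwarz inequality and \eqref{e:approx}, we get
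\begin{align*}
\int_0^\infty H_s(S_a)\,da&=1-\iint p_s(x,y)\min\{\psi(x),\psi(y)\}^2\,dm(x)\,dm(y)\\
&\le\langle\psi,\psi-P_s\psi\rangle+\langle\psi,P_s\psi\rangle^{1/2}\big(2\langle\psi,\psi-P_s\psi\rangle\big)^{1/2}\\
&\le s\lambda+\sqrt{2s\lambda}\le2\sqrt{s\lambda}.
\end{align*}
Hence, one of the sets $S_a$, $a>0$, has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C=2^{93}$. We prove (a) and (b) together, recalling that $q=\infty$ for manifolds. By assumption, $C(k/l)^2(\lambda_l+K)\le q$ and $q>0$. So, all $\lambda>\lambda_l$ sufficiently close to $\lambda_l$ satisfy
\begin{equation}\label{e:q}
2^{81}(k/l)^2(\lambda+K)\le q.
\end{equation}
It suffices to show $\lambda_k\le C(k/l)^2(\lambda+K)$ for such $\lambda$. We will use $(k+1)/(l+1)\le k/l$.

For $i\ge0$, let
\[
n_i=32^i(l+1),\qquad\Lambda_i=32^{2i}\lambda=\Big(\frac{n_i}{l+1}\Big)^2\lambda.
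\]
We call $i$ \emph{attained} if $R\le\Lambda_i$ on the non-zero elements of some subspace of $D(Q)$ of dimension $n_i$. Since $\lambda>\lambda_l$, the index $0$ is attained. Let $i_*$ be the smallest index with $n_{i_*}\ge k+1$. Then, $n_{i_*}\le32(k+1)$. If $i_*$ is attained, we get
\[
\lambda_k\le\Lambda_{i_*}\le2^{10}(k/l)^2\lambda,
\]
as desired.

Otherwise, there is $i<i_*$ such that $i$ is attained and $i+1$ is not. By Proposition~\ref{p:dichotomy}, there are $j\ge\max\{2,2^{-10}n_i\}$ disjoint functions with Rayleigh quotient at most $\Lambda:=2^{25}\Lambda_i$. Let
\[
M=\Big\lceil\frac{2^{10}(k+1)}{n_i}\Big\rceil,\qquad s=\frac{2^{-22}}{M^2(\Lambda+K)}.
\]
Then, $Mj\ge k+1$. Moreover, $n_i<k+1$ gives $M\le2^{11}(k+1)/n_i$, and therefore
\begin{equation}\label{e:M}
M^2(\Lambda+K)\le2^{22}\Big(\frac{k+1}{n_i}\Big)^2\cdot2^{25}\Big(\frac{n_i}{l+1}\Big)^2(\lambda+K)\le2^{47}(k/l)^2(\lambda+K).
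\end{equation}

We check the assumptions of Proposition~\ref{p:split}. The definition of $s$ gives $2KM^2s\le1$, and \eqref{e:q} and \eqref{e:M} give $qs\ge2^{12}$. As $s\Lambda\le2^{-22}M^{-2}$, Lemma~\ref{l:cheeger} turns the $j$ disjoint functions into $j$ pairwise disjoint sets $S$ of positive finite measure with
\[
H_s(S)\le\frac{m(S)}{1024M}<\frac{m(S)}{640M}.
\]
Thus, there are $Mj\ge k+1$ disjoint functions with Rayleigh quotient at most $2^{23}/s$. By \eqref{e:disjoint} and \eqref{e:M},
\[
\lambda_k\le\frac{2^{24}}s=2^{46}M^2(\Lambda+K)\le2^{93}(k/l)^2(\lambda+K).\qedhere
\]
\end{proof}

\begin{rem}
In the proof of (a), the manifold enters only through the positive heat kernel, the chain rule and \eqref{e:gradient}. These are also available on $RCD(-K,\infty)$ spaces, see \cite{AGS}. So, the same proof applies there, and in particular to the Neumann Laplacian of a convex domain with non-smooth boundary.
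\end{rem}

\section{Isoperimetric constants and finite graphs}\label{s:appl}

Our first application concerns compact weighted manifolds. The \emph{perimeter} $\Per(A)$ of a measurable set $A$ is the infimum of $\liminf_n\int|\nabla g_n|\,dm$ over all sequences of Lipschitz functions $g_n$ converging to $1_A$ in $L^1(X,m)$. The \emph{multi-way isoperimetric constants} are
\[
h_k=\inf\ \max_{0\le i\le k}\frac{\Per(A_i)}{m(A_i)},\qquad k\ge1,
\]
where the infimum is taken over pairwise disjoint sets $A_0,\ldots,A_k$ of positive measure. Thus, $h_1$ is the Cheeger constant.

For $K=0$, Liu \cite{Liu} proved $h_k\le Ck\sqrt{\log(1+k)}\,h_1$, improving on \cite{F13}. We remove the logarithm and allow any $h_l$ in place of $h_1$.

\begin{theorem}\label{thm:iso}
On a compact weighted manifold satisfying $CD(-K,\infty)$, we have for $k\ge l\ge1$
\[
h_k\le2^{24}\,\frac kl\,\big(h_l+\sqrt K\big).
\]
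\end{theorem}

\begin{proof}
Let $h>h_l$, and choose pairwise disjoint sets $A_0,\ldots,A_l$ of positive measure with $\Per(A_i)\le h\,m(A_i)$. Let
\[
M=\Big\lceil\frac{k+1}{l+1}\Big\rceil\le\frac{2k}l,\qquad\sqrt s=\frac{2^{-10}}{M(h+\sqrt K)}.
\]
Then, $2KM^2s\le1$. By Lemma~\ref{l:ledoux} and the definition of the perimeter,
\[
H_s(A_i)\le\sqrt s\,\Per(A_i)\le\frac{m(A_i)}{1024M}.
\]
So, Proposition~\ref{p:split} provides $M(l+1)\ge k+1$ disjoint functions $\psi$ with $R(\psi)\le2^{23}/s$. They are Lipschitz by construction. By the coarea formula,
\[
\int_0^\infty\Per(\{\psi^2>a\})\,da=\int|\nabla\psi^2|\,dm\le2R(\psi)^{1/2}\int_0^\infty m(\{\psi^2>a\})\,da.
\]
Hence, each $\psi$ has a superlevel set $A\subseteq\{\psi>0\}$ of positive measure with $\Per(A)\le2R(\psi)^{1/2}m(A)$. This gives $h_k\le2^{13}/\sqrt s=2^{23}M(h+\sqrt K)$, and we let $h\searrow h_l$.
\end{proof}

Our second application concerns the whole spectrum of a finite graph. For $l=1$, an estimate of this form is due to Liu and Peyerimhoff \cite{LP}.

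\begin{corollary}\label{c:finite}
Let $b$ be a finite connected graph over $(X,m)$ satisfying $CD(0,\infty)$, and let $D=\max_x\sum_yb(x,y)/m(x)$. Then, with the constant $C$ of Theorem~\ref{thm:main},
\[
\lambda_k\le2C\,\frac Dq\,\frac{k^2}{l^2}\,\lambda_l,\qquad1\le l\le k<\#X.
\]
\end{corollary}

\begin{proof}
If $C(k/l)^2\lambda_l\le q$, the claim follows from Theorem~\ref{thm:main}~(b) and $D\ge q$. Otherwise, it follows from the general bound $\lambda_k\le2D$.
\end{proof}

\section{Examples}\label{s:examples}

We begin with the optimality of the exponents.

\begin{example}
The interval $[0,1]$ with Lebesgue measure satisfies $CD(0,\infty)$ and has $\lambda_k=\pi^2k^2$ and $h_k=2k$. So, $\lambda_k/\lambda_l=(k/l)^2$ and $h_k/h_l=k/l$. Hence, for every pair $k\ge l$, Theorem~\ref{thm:main}~(a) and Theorem~\ref{thm:iso} are sharp up to a universal factor. Moreover, the best constant in \eqref{e:question} is at least $4$. Our method does not determine its value.
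\end{example}

The next example shows that the first alternative in Proposition~\ref{p:dichotomy} is needed, even under positive curvature.

\begin{example}
On $\R^d$ with the standard Gaussian measure, we have $\lambda_1=\ldots=\lambda_d=1$ and $\lambda_{d+1}=2$. In particular, $\lambda_{k+1}/\lambda_k$ does not tend to $1$ uniformly in the dimension. Among $j$ disjoint functions, there is one with $m(\{\psi>0\})\le1/j$. The logarithmic Sobolev inequality then gives $R(\psi)\ge\frac12\log j$. So, for large $d$, statement (ii) of Proposition~\ref{p:dichotomy} fails for the space $W$ of affine functions and $\lambda=1$.
\end{example}

Finally, we consider the role of $q$ for graphs, cf.\ \cite{LP}.

\begin{example}
Consider the Cartesian product of the complete graphs on $2$ and on $d\ge3$ vertices as a combinatorial graph. It is a Cayley graph of an abelian group and therefore satisfies $CD(0,\infty)$, see \cite{KKRT}. We have $q=1$, $D=d$, $\lambda_1=2$ and $\lambda_2=d$. Thus, \eqref{e:main} fails for large $d$. This shows that the restriction in Theorem~\ref{thm:main}~(b) is necessary and that the factor $D/q$ in Corollary~\ref{c:finite} has the right order.
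\end{example}

\end{document}
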